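\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

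\title[Recovering an elliptic curve from its twists]{Recovering an elliptic curve from the $2$-primary Tate--Shafarevich groups of its quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two elliptic curves over a number field, one of which has surjective mod-$2$ Galois representation, are $2^k$-Selmer near-companions if and only if their $2^{k+1}$-torsion subgroups are isomorphic as Galois modules. For these curves, this proves a sharpened form of a conjecture of Mazur and Rubin for every power of~$2$; the conjecture was known for the first power. It follows that the $2$-primary Tate--Shafarevich groups of the quadratic twists of such a curve determine its isogeny class. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $E$ be an elliptic curve over a number field~$K$ and let $n \ge 2$. An $n$-descent on~$E$ computes the finite group in the middle of the exact sequence
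\[ 0 \longrightarrow E(K)/nE(K) \longrightarrow \Sel_n(E) \longrightarrow \Sha(E)[n] \longrightarrow 0 , \]
where $\Sha(E)$ is the \emph{Tate--Shafarevich group}. The \emph{Selmer group} $\Sel_n(E)$ is cut out of the cohomology of the Galois module~$E[n]$ by local conditions. By Faltings' theorem~\cite{Faltings}, the modules~$E[n]$ determine $E$ up to isogeny, and one can ask how much of this information the Selmer groups retain.

A single Selmer group retains very little. Mazur and Rubin~\cite{MR} therefore consider the twists~$E^\chi$ by all quadratic characters~$\chi$ of~$K$ at once. They call two elliptic curves $E$ and~$E'$ over~$K$ \emph{$n$-Selmer near-companions} if there is a constant~$C$ such that
\[ C^{-1} \le \frac{\#\Sel_n(E^\chi)}{\#\Sel_n(E'^\chi)} \le C \qquad \text{for all $\chi$.} \]

\begin{conjecture}[Mazur--Rubin {\cite[\S\,7]{MR}}] \label{conj}
If $E$ and~$E'$ are $n$-Selmer near-companions, then $E[n] \cong E'[n]$ as Galois modules.
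\end{conjecture}

\subsection{Known results}

Mazur and Rubin show that a sufficiently strong congruence produces near-companions. For $n = 2^k$, their condition is $E[2^{k+1}] \cong E'[2^{k+1}]$; see Proposition~\ref{easy} below. Yu~\cite{Yu} proved Conjecture~\ref{conj} for $n = 2$. We know of no earlier proof for any larger~$n$.

More is known when other data are allowed. Chiu~\cite{Chiu} recovers the isogeny class from the $\ell$-Selmer ranks over \emph{all} finite extensions of~$K$, for almost all primes~$\ell$. Shiga~\cite{Shiga} distinguishes elliptic curves over~$\Q$ by the real periods of their quadratic twists.

The case $n = 2$ is special because $E^\chi[2]$ does not depend on~$\chi$, so that twisting only changes local conditions. For $n = 2^k$, the hard case is that of two curves that are congruent modulo a large power of~$2$. To separate them, one needs a twist with many independent Selmer classes of large order. Smith's work~\cite{Smith17,Smith22} on the distribution of $2^\infty$-Selmer groups provides such twists for a large class of curves. For Conjecture~\ref{conj}, however, one must at the same time control the Selmer group of a second, highly congruent curve.

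\subsection{New results in this paper}

Our main result is the following.

\begin{theorem} \label{main}
Let $E$ and~$E'$ be elliptic curves over a number field~$K$ and let $k \ge 1$. Assume that $\Gal(K(E[2])|K) \cong S_3$ and that the Galois modules $E[2^{k+1}]$ and~$E'[2^{k+1}]$ are not isomorphic. Then for every $C > 0$ there is a quadratic character~$\chi$ of~$K$ such that $\rk E^\chi(K) \le 1$ and
\[ \#\Sha(E^\chi)[2^k] > C \cdot \#\Sel_{2^k}(E'^\chi) . \]
\end{theorem}

So the sufficient condition of Mazur and Rubin is also necessary.

\begin{corollary}[Characterization of near-companions] \label{cor1}
Assume that $\Gal(K(E[2])|K) \cong S_3$ and let $k \ge 1$. Then $E$ and~$E'$ are $2^k$-Selmer near-companions if and only if $E[2^{k+1}] \cong E'[2^{k+1}]$. In particular, Conjecture~\ref{conj} holds for $E$, $E'$ and $n = 2^k$.
\end{corollary}

Already for $k = 1$, this conclusion is stronger than that of~\cite{Yu}. We also obtain a statement in which the Mordell--Weil groups do not appear.

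\begin{corollary}[$\Sha$ determines the isogeny class] \label{cor2}
Assume that $\Gal(K(E[2])|K) \cong S_3$. The following are equivalent.
\begin{enumerate}
\item $E$ and~$E'$ are isogenous over~$K$.
\item $\Sha(E^\chi)[2^\infty] \cong \Sha(E'^\chi)[2^\infty]$ for all quadratic characters~$\chi$.
\item For infinitely many~$k$, the quotient $\#\Sha(E^\chi)[2^k]/\#\Sha(E'^\chi)[2^k]$ is bounded from above as $\chi$ varies.
\end{enumerate}
\end{corollary}

We do not assume that any Tate--Shafarevich group is finite. The hypothesis on~$E$ says that the cubic in a Weierstrass equation $y^2 = f(x)$ is irreducible with nonsquare discriminant; there is no hypothesis on~$E'$. We do not prove Conjecture~\ref{conj} when $n$ is not a power of~$2$, or when neither curve satisfies this hypothesis.

The proof has three steps. We first twist at many primes at which the local conditions for $E$ and~$E'$ differ, in such a way that the $2$-Selmer group of the twist of~$E$ is almost as large as possible. We then twist again, \emph{without changing the $2$-Selmer group}, so that all of its elements become divisible by~$2^{k-1}$. Finally, global reciprocity shows that many Selmer classes of the twist of~$E'$ cannot be equally divisible.

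The first step uses results of Klagsbrun, Mazur and Rubin~\cite{KMR1,KMR2}. Most of the work is in the second step. The idea of comparing higher Cassels--Tate pairings on cubes of twists, and of combining this with a Ramsey-type argument, is due to Smith~\cite{Smith17}. The variation of the first of these pairings was determined by Smith~\cite{Smith16} and Morgan~\cite{Morgan}. We show that all the pairings are digits of one $2$-adic polynomial, and that control of its terms of degree at most~$2$ suffices to prescribe every digit.

\subsection{Examples}

Let $E$ be as in Theorem~\ref{main}, with discriminant~$\Delta$, and let $\chi_\Delta$ be the character of $K(\sqrt{\Delta})|K$.
\begin{enumerate}
\item Let $\eta$ be a quadratic character. We always have $E[2] \cong E^\eta[2]$. By Lemma~\ref{cocycle} below, $E[4] \cong E^\eta[4]$ exactly when $\eta \in \{1, \chi_\Delta\}$. So $E^{\chi_\Delta}$ is the only nontrivial quadratic twist of~$E$ that is a $2$-Selmer near-companion of~$E$.
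\item Assume that the mod-$4$ representation of~$E$ is surjective. A Galois element acting as $\left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$ on~$E[4]$ has traces $t$ and~$-t$ on $E[8]$ and~$E^{\chi_\Delta}[8]$, where $t \equiv 2 \bmod 4$. These traces differ modulo~$8$. So $E$ and~$E^{\chi_\Delta}$ are not $4$-Selmer near-companions, although their $4$-torsion subgroups are isomorphic.
\end{enumerate}

\subsection{Structure of the paper}

In Section~\ref{sec:selmer}, we describe the local conditions of a quadratic twist and introduce a group of twists that preserve the $2$-Selmer group. In Section~\ref{sec:CT}, we compute how the Cassels--Tate pairing varies in this group. In Section~\ref{sec:depth}, we use this to make all Selmer classes highly divisible. In Section~\ref{sec:bound}, we bound the Selmer group of the second curve and prove the results stated above.

\subsection{Terms and notation}

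We write $G_L$ for the absolute Galois group of a field~$L$, and $I_v \subseteq G_v$ for the inertia and decomposition groups at a place~$v$ of~$K$. Quadratic characters may be trivial. We identify $\mu_2$ and $\frac12\Z/\Z$ with~$\F_2$, and write $\bar\chi$ for a quadratic character~$\chi$ viewed as a map to~$\F_2$.

For an abelian variety~$A$, we identify $A^\chi(\bar K)$ with~$A(\bar K)$, on which $\sigma$ then acts as $\chi(\sigma)\sigma$. In particular, $A^\chi[2] = A[2]$. If $A$ is principally polarized, then $e$ is the Weil pairing on~$A[2]$. If $A(K)[2] = 0$, then we identify $\Sel_{2^m}(A)$ with the $2^m$-torsion of $\Sel_{2^\infty}(A) \subseteq \HH^1(K, A[2^\infty])$. Dimensions are taken over~$\F_2$, and $[\sigma,\tau] = \sigma\tau\sigma^{-1}\tau^{-1}$.

\section{Selmer groups of quadratic twists} \label{sec:selmer}

In this section, we collect what we need about local conditions and the Cassels--Tate pairing. The curve~$E$ is arbitrary until Section~\ref{ssec:silent}.

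\subsection{The local conditions}

Let $\cL_v^m(E^\chi) \subseteq \HH^1(K_v, E^\chi[2^m])$ be the image of the local Kummer map. It depends only on~$\chi|_{G_v}$, and it is its own orthogonal complement under the local Tate pairing.

\begin{lemma} \label{local}
Let $v \nmid 2$ be a prime of good reduction for~$E$ and let $m \ge 1$.
\begin{enumerate}
\item If $\chi$ is unramified at~$v$, then $\cL_v^m(E^\chi)$ is the group of unramified classes.
\item If $\chi$ is ramified at~$v$, then $E^\chi[2^m]^{I_v} = E[2]$, and there is an isomorphism
\[ \delta_m \colon E(K_v)[2] \longrightarrow \cL_v^m(E^\chi), \qquad P \longmapsto \bigl(\sigma \mapsto \chi(\sigma)\sigma\tilde P - \tilde P\bigr), \]
where $2^m \tilde P = P$. The map $2^{m-1} \colon E^\chi[2^m] \to E[2]$ takes $\delta_m(P)$ to~$\delta_1(P)$. No nonzero element of~$\cL_v^m(E^\chi)$ is unramified.
\end{enumerate}
\end{lemma}

\begin{proof}
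The first statement is standard. In the ramified case, $I_v$ acts on~$E^\chi[2^\infty]$ through~$\chi$, so its invariants are~$E[2]$. As $v \nmid 2$, this implies that $E(K_v)[2]$ maps isomorphically to $E^\chi(K_v)/2^m E^\chi(K_v)$, and $\delta_m$ is the Kummer map. Let $\iota \in I_v$ with $\chi(\iota) = -1$. A coboundary takes a value in~$2E[2^m]$ at~$\iota$, whereas $\delta_m(P)(\iota) = -2\tilde P$ has order~$2^m$ when $P \ne 0$.
\end{proof}

\begin{proposition}[Mazur--Rubin] \label{easy}
If $E[2^{k+1}] \cong E'[2^{k+1}]$, then $E$ and~$E'$ are $2^k$-Selmer near-companions.
\end{proposition}

\begin{proof}
By Lemma~\ref{local}, the isomorphism identifies $\cL_v^k(E^\chi)$ with~$\cL_v^k(E'^\chi)$ for all~$v$ outside a finite set that is independent of~$\chi$. At the places in this set, the order of $\HH^1(K_v, E^\chi[2^k])$ is bounded.
\end{proof}

\subsection{Changing the local condition at one prime}

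Let $T$ be a finite set of places containing the infinite places, the primes above~$2$ and the primes of bad reduction. Let $\omega = (\omega_v)_{v \in T}$ be a family of quadratic characters of the groups~$G_v$. We define $\Sel(E,\omega)$ to be the group of classes in $\HH^1(K, E[2])$ that are unramified outside~$T$ and lie in $\cL_v^1(E^{\omega_v})$ for all $v \in T$.

\begin{lemma}[Klagsbrun--Mazur--Rubin] \label{raise}
Let $\fq \notin T$ split completely in~$K(E[2])$. Extend $\omega$ to $T \cup \{\fq\}$ by one of the two ramified quadratic characters at~$\fq$. Then $\dim \Sel(E,\omega)$ increases by at most~$2$. Moreover:
\begin{enumerate}
\item If $\Sel(E,\omega)$ restricts to zero at~$\fq$, then the dimension increases by~$2$ for one of the two characters.
\item Otherwise, the dimension increases for neither of them.
\end{enumerate}
\end{lemma}

\begin{proof}
See~\cite[\S\,7]{KMR2}; we recall the argument. The groups $\HH^1(K_v, E[2])$ carry quadratic forms that refine the Tate pairings, vanish on the Kummer images, and have sum zero on global classes~\cite[\S\,4]{PR}. These forms are unchanged by quadratic twists~\cite[\S\,5]{KMR1}.

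The space $\HH^1(K_\fq, E[2])$ has dimension~$4$. Let $U$ be its unramified subspace, and let $W$ be the image of the global classes that satisfy the local conditions away from~$\fq$. By Poitou--Tate duality, $W$ is an isotropic plane. If $\cL$ is the new local condition, then the dimension changes by $\dim(W \cap \cL) - \dim(W \cap U)$. Since $\cL \cap U = 0$, this gives the upper bound and~(2).

In case~(1), $W$ is an isotropic complement of~$U$. Such complements correspond to alternating forms on a plane, so there are exactly two. The maps~$\delta_1$ for the two ramified characters differ by an isomorphism $E[2] \to U$. Hence their images are distinct, and one of them is~$W$.
\end{proof}

\begin{lemma} \label{global}
There is a quadratic character~$\chi_0$ of~$K$ that restricts to~$\omega_v$ at all $v \in T$ and is ramified at just one prime $\fq_0 \notin T$. The dimensions of $\Sel_2(E^{\chi_0})$ and~$\Sel(E,\omega)$ differ by at most~$4$.
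\end{lemma}

\begin{proof}
By weak approximation, there is $a \in K^\times$ such that $K(\sqrt a)$ has the required behavior at~$T$. Let $\mathfrak a$ be the part of the ideal~$(a)$ prime to~$T$. Every ray class contains infinitely many primes, so there is a prime $\fq_0 = b\mathfrak a \notin T$ with $b$ a square at all $v \in T$. We take the character of~$K(\sqrt{ab})$. The two Selmer groups have the same local conditions away from~$\fq_0$, and $\dim \HH^1(K_{\fq_0}, E[2]) \le 4$.
\end{proof}

\subsection{Silent twists} \label{ssec:silent}

From now on, we write $V = E[2]$ and assume that $\Gal(K(V)|K) \cong S_3$. Then $V$ is an absolutely simple $G_K$-module.

\begin{lemma} \label{kummer}
Let $L|K$ be a finite Galois extension containing~$K(V)$, and let $U \subseteq \HH^1(K,V)$ be a finite subgroup that meets $\HH^1(L|K, V)$ trivially. Then the evaluation map $G_L \to \Hom(U,V)$ is surjective. If $L$ is the compositum of~$K(V)$ and quadratic extensions of~$K$, then $\HH^1(L|K,V) = 0$.
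\end{lemma}

\begin{proof}
The image is a $G_K$-submodule of the semisimple module $\Hom(U,V)$. If it is proper, then it is killed by a nonzero equivariant map to~$V$. Such a map is evaluation at some $0 \neq c \in U$, and then $c$ restricts to zero on~$G_L$, a contradiction. In the last statement, $\Gal(L|K)$ has a normal subgroup of order~$3$ that fixes no nonzero vector, so we can use inflation-restriction.
\end{proof}

Let $\Sigma$ be a finite set of places containing the infinite places, the primes above~$2$ and the primes of bad reduction for~$E$.

\begin{definition}
A prime $\fq \notin \Sigma$ is \emph{silent} if its Frobenius has order~$3$ on~$V$. We denote by $\cX = \cX(E,\Sigma)$ the group of quadratic characters that are trivial on~$G_v$ for all $v \in \Sigma$ and are ramified only at silent primes.
\end{definition}

If $\fq$ is silent, then $\HH^0(K_\fq,V) = 0$, so $\HH^1(K_\fq,V) = 0$ by local duality and the Euler characteristic formula. The same holds for every finite $G_K$-module all of whose composition factors are~$V$. Together with Lemma~\ref{local}\,(1), this shows that
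\[ \Sel_2(E^\chi) = \Sel_2(E) \qquad \text{for all $\chi \in \cX$.} \]

\subsection{Higher Cassels--Tate pairings}

For an abelian variety~$A$ over~$K$, we view the Cassels--Tate pairing $\langle\ ,\ \rangle_A$ as a pairing of $\Sel_{2^\infty}(A)$ with $\Sel_{2^\infty}(A^\vee)$. We use the following facts; see~\cite{Cassels} and~\cite[\S\,I.6]{Milne}.
\begin{enumerate}
\item[(CT1)] If $f \colon A \to A'$ is a homomorphism, then $\langle fa, y \rangle_{A'} = \langle a, f^\vee y \rangle_A$.
\item[(CT2)] An element of $\Sel_{2^\infty}(A^\vee)$ is divisible by~$2$ in this group if and only if it is orthogonal to~$\Sel_2(A)$.
\item[(CT3)] The pairing is alternating when $A$ is an elliptic curve.
\end{enumerate}

\begin{definition}
We say that $\chi \in \cX$ has \emph{depth $\ge m$} if $\Sel_2(E) \subseteq 2^{m-1}\Sel_{2^\infty}(E^\chi)$. In this case, we define a bilinear form on~$\Sel_2(E)$ by
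\[ \theta_m^\chi(c,c') = \langle c, y' \rangle_{E^\chi} \in \F_2, \qquad \text{where $2^{m-1}y' = c'$.} \]
\end{definition}

This does not depend on the choice of~$y'$, since $c$ is divisible by~$2^{m-1}$. The form~$\theta_m^\chi$ is alternating by~(CT3). By~(CT2), it vanishes if and only if $\chi$ has depth $\ge m+1$.

\section{Computing the Cassels--Tate pairing on silent twists} \label{sec:CT}

We fix a basis $c_1, \dots, c_h$ of~$\Sel_2(E)$ and identify bilinear forms with their Gram matrices. In Section~\ref{ssec:poly}, we express all the forms~$\theta_m^\chi$ in terms of one polynomial. The remainder of the section shows how to prescribe the leading digits of its linear coefficients and of some of its quadratic coefficients.

\subsection{A polynomial formula} \label{ssec:poly}

Let $\psi_1, \dots, \psi_r \in \cX$. For $x \in \{0,1\}^r$ and $J \subseteq \{1,\dots,r\}$, we set $\chi_x = \prod_i \psi_i^{x_i}$ and $x^J = \prod_{i \in J} x_i$.

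\begin{proposition} \label{poly}
There are matrices $n_J \in \Mat_h(\Z_2)$, with
\[ n_J \equiv 0 \bmod 2^{\#J - 1} \qquad \text{for $J \ne \emptyset$,} \]
such that $N(x) = \sum_J n_J x^J$ has the following property for all $x \in \{0,1\}^r$ and $m \ge 1$. The character~$\chi_x$ has depth $\ge m$ if and only if $N(x) \equiv 0 \bmod 2^{m-1}$, and then $\theta_m^{\chi_x} = N(x)/2^{m-1} \bmod 2$.
\end{proposition}

\begin{proof}
Let $G = \{\pm1\}^r$, with standard generators $g_1, \dots, g_r$, and let $G_K$ act on $\Z[G]$-modules through $(\psi_1, \dots, \psi_r)$. A $\Z[G]$-lattice~$\Lambda$ gives an abelian variety $\Lambda \otimes E$ over~$K$ with dual $\Hom(\Lambda,E)$; compare~\cite{MRS}. These varieties have good reduction outside $\Sigma$ and the silent primes. Since $G$ is a $2$-group, all composition factors of their $2$-power torsion are~$V$. Hence an injection between Galois subquotients of these torsion groups induces an injection on~$\HH^1(K,-)$.

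Let $\fm \subseteq \Z[G]$ be the ideal generated by $\mu_0 = 2$ and the elements $\mu_i = 1 - g_i$. We set $R = \Z[G] \otimes E$ and $R' = \fm \otimes E$. The ring homomorphism $\varepsilon_x \colon \Z[G] \to \Z$, $g_i \mapsto 1 - 2x_i$, maps $\fm$ onto~$2\Z$. So $\varepsilon_x$ and $\frac12\varepsilon_x|_\fm$ induce homomorphisms
\[ \varepsilon_x \colon R \longrightarrow E^{\chi_x} \qquad\text{and}\qquad f_x \colon R' \longrightarrow E^{\chi_x} . \]
We proceed in three steps.

\smallskip
(1) Let $Y = \Sel_{2^\infty}(R^\vee)$. The subgroup of~$R^\vee$ killed by~$\fm$ is a copy of~$V$, embedded by~$\varepsilon_x^\vee$; this embedding is independent of~$x$. Since $(\mu_0, \dots, \mu_r)$ embeds $R^\vee[2^\infty]/V$ in $R^\vee[2^\infty]^{r+1}$, every element of~$Y[\fm]$ comes from a unique class in~$\HH^1(K,V)$. This class lies in~$\Sel_2(E)$. Indeed, at $v \in \Sigma$ the map $\varepsilon_0^\vee \colon E \to R^\vee$ is a split injection over~$K_v$, at silent primes there is no condition, and at the other primes the class is unramified. So $Y[\fm] = \Sel_2(E)$.

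Choose $\xi_1, \dots, \xi_h \in \Hom(Y, \Q_2/\Z_2)$ with $\xi_b(c_a) = \frac12\delta_{ab}$. By Nakayama's lemma, they generate $\Hom(Y, \Q_2/\Z_2)$ over the local ring~$\Z_2[G]$.

\smallskip
(2) Define $\kappa \colon V \to R'[2]$ by $\kappa(P) = \mu_0 \otimes P$. This is equivariant, since $(g-1)\mu_0 \otimes P = (g-1) \otimes 2P = 0$ for $g \in G$. The composition $f_x \kappa$ is the inclusion of~$V$. For $v \in \Sigma$, the map~$\kappa$ extends to a homomorphism $E \to R'$ over~$K_v$. Checking the other places as in~(1), we find that $\kappa(c_a) \in \Sel_2(R')$. By~(CT1),
\[ \langle c_a, y \rangle_{E^{\chi_x}} = \langle \kappa(c_a), f_x^\vee y \rangle_{R'} \qquad \text{for all $y \in \Sel_{2^\infty}(E^{\chi_x})$.} \]

The generators~$\mu_i$ give a homomorphism $s \colon R^{r+1} \to R'$ whose dual is injective. So $s^\vee$ embeds $\Sel_{2^\infty}(R'^\vee)$ in~$Y^{r+1}$. We extend the functional $\langle \kappa(c_a), - \rangle_{R'}$ to~$Y^{r+1}$. By~(1), we can write the $i$th component of the extension as $\sum_b \gamma_{abi}\,\xi_b$ with $\gamma_{abi} \in \Z_2[G]$. Since $f_x s = (\varepsilon_x, x_1\varepsilon_x, \dots, x_r\varepsilon_x)$, we obtain
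\begin{equation} \label{eq:N}
\langle c_a, y \rangle_{E^{\chi_x}} = \sum_b N_{ab}(x)\,\xi_b(\varepsilon_x^\vee y),
\end{equation}
where
\[ N_{ab}(x) = \varepsilon_x(\gamma_{ab0}) + \sum_{i=1}^r x_i\,\varepsilon_x(\gamma_{abi}) . \]
The coefficient of~$x^J$ in~$\varepsilon_x(\gamma)$ is divisible by~$2^{\#J}$ for every $\gamma \in \Z_2[G]$. Using $x_i^2 = x_i$, we see that $N$ has an expansion of the required form.

\smallskip
(3) We use induction on~$m$. For $m = 1$, the two conditions in the statement are empty. Assume that both hold for~$m$. Taking $y$ with $2^{m-1}y = c_b$ in~\eqref{eq:N} gives $\theta_m^{\chi_x}(c_a,c_b) = N_{ab}(x)/2^{m-1} \bmod 2$. This also shows that the two conditions for $m+1$ are equivalent.
\end{proof}

Modulo~$2$, the polynomial~$N$ has degree at most~$1$. Hence
\begin{equation} \label{eq:linear}
\theta_1^{\chi\psi} = \theta_1^\chi + \theta_1^\psi + \theta_1^1 \qquad \text{for all $\chi, \psi \in \cX$.}
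\end{equation}

\subsection{Twisting at one prime}

Let $A$ be a principally polarized abelian variety over~$K$, and let $c$ and~$c'$ be cocycles representing elements of~$\Sel_2(A)$. The Kummer images are isotropic, so the class of $c \cup c'$ in $\HH^2(K,\mu_2)$ is locally trivial, hence trivial. We choose a cochain $\beta \colon G_K \to \F_2$ with $d\beta = c \cup c'$. For $F \in G_K$ such that $F - 1$ is invertible on~$A[2]$, we set
\[ \Gamma(F) = \beta(F) + e\bigl((F-1)^{-1}c(F), c'(F)\bigr) . \]
The following formula goes back to~\cite{Smith16,Morgan}. We include a proof in the form that we need.

\begin{lemma} \label{variation}
Let $L|K$ be a finite Galois extension through whose Galois group $c$, $c'$, $\beta$ and the action on~$A[2]$ factor. Let $\Sigma'$ be a finite set containing the places that are infinite, above~$2$, bad for~$A$ or ramified in~$L$. Let $\psi$ be a quadratic character that is trivial at all $v \in \Sigma'$ and ramified at exactly one prime~$\fq$. Assume that a Frobenius element~$F$ at~$\fq$ fixes no nonzero point of~$A[2]$. Then $\Sel_2(A^\psi) = \Sel_2(A)$, and
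\[ \langle c, c' \rangle_{A^\psi} - \langle c, c' \rangle_A = \Gamma(F) . \]
\end{lemma}

\begin{proof}
The local conditions agree at all places, since $\HH^1(K_\fq, A[2]) = 0$. We use the description of the pairing in~\cite[\S\,12.2]{PS}. Choose a cochain~$\tilde c$ with values in~$A[4]$ such that $2\tilde c = c$, and a $2$-cochain~$\epsilon$ with values in~$\bar K^\times$ such that $d\epsilon = d\tilde c \cup c'$. For each~$v$, choose a Kummer cocycle $c_v \colon G_v \to A[4]$ with $2c_v = c|_{G_v}$. Then
\[ \langle c, c' \rangle_A = \sum_v \inv_v\bigl((\tilde c - c_v) \cup c' - \epsilon\bigr) . \]

For the twisted action, the coboundary of~$\tilde c$ is $d\tilde c + \bar\psi \cup c$. So for~$A^\psi$ we can keep~$\tilde c$ and replace $\epsilon$ by $\epsilon + \bar\psi \cup \beta$. The cocycle~$c_v$ is replaced by $c_v + u_v$, where $u_v$ is a cochain with values in~$A[2]$. The difference of the two pairings is therefore
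\[ \sum_v \inv_v(u_v \cup c' + \bar\psi \cup \beta) . \]

For $v \in \Sigma'$, we take $u_v = 0$, and the term vanishes. For $v \notin \Sigma' \cup \{\fq\}$, all cochains in the term are inflated from $G_v/I_v \cong \hat\Z$, so it vanishes as well.

At~$\fq$, we have $c = dP$ with $P = (F-1)^{-1}c(F)$. We take as Kummer cocycles the coboundaries of a half of~$P$ for the two actions; then $u_\fq = \bar\psi \cup P$. The term becomes $\inv_\fq\bigl(\bar\psi \cup (P \cup c' + \beta)\bigr)$. Here $P \cup c' + \beta$ is an unramified character of~$G_\fq$, and $\psi$ is ramified. So the invariant is the value of this character at~$F$, which is~$\Gamma(F)$.
\end{proof}

\begin{lemma} \label{commutator}
If $\sigma, \tau \in G_K$ act trivially on~$A[2]$, then
\[ \Gamma([\sigma,\tau]F) = \Gamma(F) + e(c(\sigma), c'(\tau)) + e(c(\tau), c'(\sigma)) . \]
\end{lemma}

\begin{proof}
The element $z = [\sigma,\tau]$ acts trivially on~$A[2]$, and $c(z) = c'(z) = 0$. The relation
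\[ \beta(\rho\rho') = \beta(\rho) + \beta(\rho') + e(c(\rho), \rho c'(\rho')) \]
gives $\Gamma(zF) = \Gamma(F) + \beta(z)$. Applied to $\sigma\tau = z\tau\sigma$, it gives the stated value of~$\beta(z)$.
\end{proof}

\subsection{Comparing the pairings $\theta_2$}

For $\eta \in \cX$, let $A_\eta$ be the twist of $E \times E$ in which the elements~$\sigma$ with $\eta(\sigma) = -1$ exchange the two factors. We give it the product polarization. There is an exact sequence
\[ 0 \longrightarrow V \stackrel{i}{\longrightarrow} A_\eta[2] \stackrel{\pi}{\longrightarrow} V \longrightarrow 0 \]
with $i(P) = (P,P)$ and $\pi(P,P') = P + P'$, and $e(i(P), w) = e(P, \pi(w))$. As before, $\Sel_2(A_\eta^\chi)$ is independent of $\chi \in \cX$.

\begin{lemma} \label{weil}
Let $\chi, \eta \in \cX$, and assume that $\chi$ and~$\chi\eta$ have depth $\ge 2$. Then $\pi \colon \Sel_2(A_\eta) \to \Sel_2(E)$ is surjective, and for all $w, w' \in \Sel_2(A_\eta)$,
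\[ \langle w, w' \rangle_{A_\eta^\chi} = (\theta_2^\chi + \theta_2^{\chi\eta})(\pi w, \pi w') . \]
\end{lemma}

\begin{proof}
The maps $P \mapsto (P, \pm P)$ are homomorphisms $i_+ \colon E^\chi \to A_\eta^\chi$ and $i_- \colon E^{\chi\eta} \to A_\eta^\chi$. Their duals are $\pi_\pm(P,P') = P \pm P'$. On $2$-torsion, they induce $i$ and~$\pi$.

Let $c \in \Sel_2(E)$. Choose $y_+ \in \Sel_4(E^\chi)$ and $y_- \in \Sel_4(E^{\chi\eta})$ with $2y_\pm = c$, and set $w_c = i_+y_+ - i_-y_-$. Then $2w_c = 0$ and $\pi w_c = 2y_+ = c$. This proves surjectivity. By~(CT1),
\[ \langle w, w_c \rangle_{A_\eta^\chi} = \langle \pi w, y_+ \rangle_{E^\chi} - \langle \pi w, y_- \rangle_{E^{\chi\eta}} , \]
which is the formula for $w' = w_c$.

It remains to treat~$w'$ with $\pi w' = 0$. Then $w' = i(z)$ for some $z \in \HH^1(K,V)$. We have $z \in \Sel_2(E)$, by the local argument in step~(1) of the proof of Proposition~\ref{poly}. So $\langle w, w' \rangle_{A_\eta^\chi} = \theta_1^\chi(\pi w, z) = 0$.
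\end{proof}

\subsection{Prescribing the variation}

For the first part of the next result, compare~\cite{Morgan}.

\begin{proposition} \label{control} \strut
\begin{enumerate}
\item Let $B$ be an alternating form on~$\Sel_2(E)$. For infinitely many primes~$\fq$, there is $\psi \in \cX$, ramified exactly at~$\fq$, with $\theta_1^\psi = B$.
\item Let $\eta_1, \dots, \eta_l \in \cX$, where $\eta_s$ is ramified exactly at~$\fq_s$ and the primes~$\fq_s$ are distinct. Assume that $1, \eta_1, \dots, \eta_l$ have depth $\ge 2$. Let $B_1, \dots, B_l$ be alternating forms on~$\Sel_2(E)$. Then there is $\psi \in \cX$ such that $\psi$ and all $\eta_s\psi$ have depth $\ge 2$ and
\[ \theta_2^{\eta_s\psi} + \theta_2^{\eta_s} + \theta_2^\psi + \theta_2^1 = B_s \qquad \text{for all $s$.} \]
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both parts together, taking $l = 0$ in~(1). By Lemma~\ref{weil}, there are $w_{s,a} \in \Sel_2(A_{\eta_s})$ with $\pi w_{s,a} = c_a$. We fix cocycles for all these classes. For $a < b$, let $\Gamma_{ab}$ and~$\Gamma_{s,ab}$ be the functions~$\Gamma$ attached to $(E, c_a, c_b)$ and $(A_{\eta_s}, w_{s,a}, w_{s,b})$.

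Choose $L \supseteq K(V)$ and $\Sigma' \supseteq \Sigma$ as in Lemma~\ref{variation} for all of these data. After enlarging both, we can assume that the ring of $\Sigma'$-integers has class number one and that $L$ contains the field~$L'$ generated over~$K$ by the square roots of the $\Sigma'$-units.

Call $F \in G_K$ \emph{admissible} if it has order~$3$ on~$V$ and is trivial on~$L'$. The square of any element that has order~$3$ on~$V$ is admissible. By Chebotarev's theorem, an admissible~$F$ agrees on~$L$ with a Frobenius element at infinitely many primes $\fq \notin \Sigma'$. All $\Sigma'$-units are squares modulo such a prime. So, by class field theory, the quadratic residue symbol at~$\fq$ extends to a character $\psi \in \cX$ that is trivial at~$\Sigma'$ and ramified exactly at~$\fq$. Lemma~\ref{variation} gives
\[ (\theta_1^\psi + \theta_1^1)(c_a,c_b) = \Gamma_{ab}(F) . \]
In part~(2), if all $\Gamma_{ab}(F)$ vanish, then $\psi$ has depth $\ge 2$, and so does $\eta_s\psi$ by~\eqref{eq:linear}. Lemmas \ref{variation} and~\ref{weil} then give
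\[ (\theta_2^{\eta_s\psi} + \theta_2^{\eta_s} + \theta_2^\psi + \theta_2^1)(c_a,c_b) = \Gamma_{s,ab}(F) . \]
All these forms are alternating. It therefore suffices to show that the values $\Gamma_{ab}(F)$ and~$\Gamma_{s,ab}(F)$ for $a < b$ can be prescribed arbitrarily.

Let $H \subseteq G_K$ be the subgroup acting trivially on~$V$ and on all~$A_{\eta_s}[2]$. Multiplication by a commutator of elements of~$H$ preserves admissibility. Fix $a_0 < b_0$ and $P, P' \in V$ with $e(P,P') = 1$. By Lemma~\ref{kummer}, there are $\sigma, \tau \in H$ with
\[ c_a(\sigma) = \delta_{aa_0}P \quad\text{and}\quad c_a(\tau) = \delta_{ab_0}P' \qquad \text{for all $a$.} \]
By Lemma~\ref{commutator}, multiplying $F$ by~$[\sigma,\tau]$ changes $\Gamma_{a_0b_0}(F)$ and no other~$\Gamma_{ab}(F)$. So we can prescribe all~$\Gamma_{ab}(F)$.

Now fix $s_0$ as well, and let $\rho$ be an element of the inertia group at~$\fq_{s_0}$ with $\eta_{s_0}(\rho) = -1$. It acts trivially on~$V$ and on $A_{\eta_s}[2]$ for $s \ne s_0$, and $\rho - 1 = i\pi$ on~$A_{\eta_{s_0}}[2]$. So the element $\sigma' = [\rho,\sigma] \in H$ satisfies
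\[ c_a(\sigma') = 0, \qquad w_{s,a}(\sigma') = (\rho - 1)\,w_{s,a}(\sigma) = \delta_{ss_0}\delta_{aa_0}\,i(P) . \]
We have $e(i(P), w_{s,b}(\tau)) = e(P, c_b(\tau)) = \delta_{bb_0}$. By Lemma~\ref{commutator}, multiplying $F$ by~$[\sigma',\tau]$ changes $\Gamma_{s_0,a_0b_0}(F)$ and none of the other values of either kind.
\end{proof}

\section{Constructing twists with large Tate--Shafarevich group} \label{sec:depth}

We have no control over the coefficients of degree at least~$3$ in Proposition~\ref{poly}. In this section, we use Ramsey's theorem to make them so regular that their contributions cancel.

\subsection{Solving a congruence}

We use Ramsey's theorem in the following form. If the subsets of size at most~$m$ of a sufficiently large finite set are colored with a given number of colors, then there is a subset of any prescribed size on which the color depends only on the cardinality.

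\begin{lemma} \label{ramsey}
Let $m \ge 2$ and $h \ge 0$. The following holds when $l$ is sufficiently large. Let $B$ and~$n_J$, for $J \subseteq \{1,\dots,l\} \times \{1,2\}$, be elements of $\Mat_h(\Z/2^m\Z)$ such that
\[ n_J \equiv 0 \bmod 2^{\#J-1} \quad (J \neq \emptyset), \qquad n_{\{(s,1),(t,2)\}} \equiv 2\delta_{st}B \bmod 4 . \]
Then there is a set~$X$ with $\sum_{J \subseteq X} n_J = n_\emptyset + 2^{m-1}B$.
\end{lemma}

\begin{proof}
Note that $n_J = 0$ when $\#J > m$. We attach a word to~$J$ by running through $s = 1, \dots, l$ and writing $\mathsf a$, $\mathsf b$, $\mathsf c$ or nothing, according to whether $J$ contains only~$(s,1)$, only~$(s,2)$, both or neither. Let $r$ be a large multiple of $2^m\,m!$. By Ramsey's theorem, we can discard indices and renumber the others, so that $l = 2r$ and $n_J$ depends only on the word of~$J$.

For $Z \subseteq \{1,\dots,r\}$, let $X_Z$ be the union of the $r$ pairs
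\[ \{(2t-1,1),(2t-1,2)\} \quad (t \in Z), \qquad \{(2t-1,1),(2t,2)\} \quad (t \notin Z) . \]
We set $f(Z) = \sum_{J \subseteq X_Z} n_J$ and define matrices~$f_I$ by $f(Z) = \sum_{I \subseteq Z} f_I$.

A subset $J \subseteq X_Z$ is given by a \emph{selection} of neither, the first, the second or both elements from each pair. Fix a selection and vary~$Z$. If both elements of the $t$th pair are selected, then this pair contributes $\mathsf c$ to the word when $t \in Z$ and $\mathsf{ab}$ when $t \notin Z$. In the three other cases, its contribution does not depend on~$Z$. So a selection can contribute to~$f_I$ only if it takes both elements of the $t$th pair for all $t \in I$. It follows that
\begin{equation} \label{eq:fI}
f_I \equiv 0 \bmod 2^{2\#I - 1} \quad (I \ne \emptyset), \qquad f_{\{t\}} \equiv 2B \bmod 4 .
\end{equation}
For the second congruence, note that selections of three or more elements contribute multiples of~$4$.

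We next compute $f_\emptyset = f(\emptyset)$. Grouping the selections by the number~$\nu$ of pairs that they meet gives
\[ f_\emptyset = n_\emptyset + \sum_{\nu=1}^m \binom{r}{\nu}\gamma_\nu \]
with certain matrices~$\gamma_\nu$. These binomial coefficients are divisible by~$2^m$, so $f_\emptyset = n_\emptyset$.

If $r$ is large enough, then a second application of Ramsey's theorem gives a set~$Z$ of size~$2^{m-2}$ such that $f_I$, for $I \subseteq Z$, depends only on $\nu = \#I$. Call this matrix~$f_\nu$. Then
\[ f(Z) = n_\emptyset + 2^{m-2}f_1 + \sum_{\nu \ge 2} \binom{2^{m-2}}{\nu} f_\nu . \]
By~\eqref{eq:fI}, $2^{m-2}f_1 = 2^{m-1}B$, and the term with index $\nu \ge 2$ is divisible by $2$ to the power
\[ (m - 2 - v_2(\nu)) + (2\nu - 1) \ge m . \]
So we can take $X = X_Z$.
\end{proof}

\subsection{Prescribing the higher pairings}

\begin{proposition} \label{step}
Assume that the trivial character has depth $\ge m$, and let $B$ be an alternating form on~$\Sel_2(E)$. Then there is $\chi \in \cX$ of depth $\ge m$ with $\theta_m^\chi = \theta_m^1 + B$.
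\end{proposition}

\begin{proof}
For $m = 1$, this follows from Proposition~\ref{control}\,(1). Let $m \ge 2$ and take $l$ as in Lemma~\ref{ramsey}. Proposition~\ref{control}\,(1) gives characters $\eta_1, \dots, \eta_l$ of depth $\ge 2$, each ramified at a single prime, with these primes distinct. Part~(2) then gives $\psi_1, \dots, \psi_l$ of depth $\ge 2$ such that
\[ \theta_2^{\eta_s\psi_t} + \theta_2^{\eta_s} + \theta_2^{\psi_t} + \theta_2^1 = \delta_{st}B . \]
We apply Proposition~\ref{poly} to these $2l$ characters, indexing $\eta_s$ by~$(s,1)$ and $\psi_t$ by~$(t,2)$. The displayed relation says that $n_{\{(s,1),(t,2)\}} \equiv 2\delta_{st}B \bmod 4$. By Lemma~\ref{ramsey}, there is~$x$ with
\[ N(x) \equiv N(0) + 2^{m-1}B \bmod 2^m . \]
Since $N(0) \equiv 0 \bmod 2^{m-1}$, the character~$\chi_x$ has the required properties.
\end{proof}

\begin{corollary} \label{deep}
For every $k \ge 1$, there is $\chi \in \cX$ of depth $\ge k$ such that $\rk E^\chi(K) \le 1$ and $\#\Sha(E^\chi)[2^k] \ge 2^{k(h-1)}$, where $h = \dim\Sel_2(E)$. For $k = 1$, we can take $\chi$ to be ramified at only one prime.
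\end{corollary}

\begin{proof}
We apply Proposition~\ref{step} for $m = 1, \dots, k$ in turn. After each step, we replace $E$ by its twist and add the newly ramified primes to~$\Sigma$; this replaces $\cX$ by a subgroup. For $m < k$, we make $\theta_m$ vanish. For $m = k$, we arrange that the radical of~$\theta_k$ has dimension at most~$1$.

For the product~$\chi$ of the characters used, we have $\Sel_{2^k}(E^\chi) \cong (\Z/2^k\Z)^h$. The radical contains the image of $E^\chi(K)/2E^\chi(K)$, so the rank is at most~$1$. As $E^\chi(K)[2] = 0$, the bound for~$\Sha$ follows. The last claim comes from Proposition~\ref{control}\,(1).
\end{proof}

\section{Bounding the Selmer group of the second curve} \label{sec:bound}

We now prove Theorem~\ref{main}. Let $j \ge 0$ be the largest integer with $E[2^j] \cong E'[2^j]$; by assumption, $j \le k$. Let $S$ consist of the infinite places, the primes above~$2$ and the primes of bad reduction for $E$ or~$E'$. For each $n \ge 1$, we construct a character~$\chi$ such that $\rk E^\chi(K) \le 1$ and
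\begin{equation} \label{eq:goal}
\log_2 \#\Sha(E^\chi)[2^k] - \log_2 \#\Sel_{2^k}(E'^\chi) \ge n - O(1) .
\end{equation}
Here and below, the implied constants are independent of~$n$.

\subsection{The case of non-isomorphic $2$-torsion}

Assume that $j = 0$. We set $V' = E'[2]$, $L = K(V,V')$ and $C_0 = \dim \HH^1(L|K, V')$. We start with $T = S$ and trivial local characters, and add $n$ primes to~$T$, one at a time, as follows.

If $\dim\Sel(E',\omega) \le C_0$, then we set $\sigma = 1$. Otherwise, some $c' \in \Sel(E',\omega)$ is nonzero on~$G_L$. Evaluation maps $G_L$ onto a $G_K$-submodule of
\[ \Hom(\Sel(E,\omega), V) \oplus V' . \]
The two summands have no composition factor in common, so this submodule is the direct sum of its projections. Hence there is $\sigma \in G_L$ with $c'(\sigma) \ne 0$ and $c(\sigma) = 0$ for all $c \in \Sel(E,\omega)$.

In both cases, we add a prime whose Frobenius agrees with~$\sigma$ on $L$ and on the classes just considered. We choose the local character as in Lemma~\ref{raise}\,(1) for~$E$. By the same lemma, $\dim\Sel(E',\omega)$ can increase only when it is at most~$C_0$, and then by at most~$2$. After $n$ steps, we have
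\[ \dim\Sel(E,\omega) \ge 2n \qquad\text{and}\qquad \dim\Sel(E',\omega) = O(1) . \]

Let $\chi_0$ and~$\fq_0$ be as in Lemma~\ref{global}. We apply the case $k = 1$ of Corollary~\ref{deep} to~$E^{\chi_0}$ and $\Sigma = T \cup \{\fq_0\}$, and multiply the resulting character by~$\chi_0$. This gives $\chi$ with $\rk E^\chi(K) \le 1$ and $\dim\Sha(E^\chi)[2] \ge 2n - O(1)$. The local conditions for $\Sel_2(E'^\chi)$ and~$\Sel(E',\omega)$ differ at no more than two primes, which do not divide~$2$. So
\[ \#\Sel_{2^k}(E'^\chi) \le (\#\Sel_2(E'^\chi))^k = O(1) , \]
and \eqref{eq:goal} follows.

\subsection{The case of isomorphic $2$-torsion: Choosing the twist}

Assume that $j \ge 1$, and fix an isomorphism $\alpha \colon E[2^j] \to E'[2^j]$ of Galois modules. We extend it to an isomorphism of abstract groups $E[2^{j+1}] \to E'[2^{j+1}]$, which we use to identify the two. Write $\sigma'$ for the action of $\sigma \in G_K$ that comes from~$E'$. Since $\sigma' - \sigma$ kills $2E[2^{j+1}]$, there is $\phi(\sigma) \in \End(V)$ such that
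\begin{equation} \label{eq:phi}
\sigma'P - \sigma P = \phi(\sigma)(2^j\sigma P) \qquad \text{for all $P \in E[2^{j+1}]$.}
\end{equation}

\begin{lemma} \label{cocycle}
The map~$\alpha$ extends to an isomorphism of Galois modules $E[2^{j+1}] \to E'[2^{j+1}]$ if and only if $\phi$ vanishes on~$G_{K(V)}$. This equivalence does not require $j$ to be maximal.
\end{lemma}

\begin{proof}
The map~$\phi$ is a cocycle with values in~$\End(V)$. Two extensions of~$\alpha$ as a map of groups differ by $P \mapsto P + u(2^jP)$ for some $u \in \End(V)$, and this changes $\phi$ by the coboundary of~$u$. So an equivariant extension exists exactly when the class of~$\phi$ is trivial. The module~$V$ is free over a Sylow $2$-subgroup of~$S_3$, hence so is~$\End(V)$. Therefore $\HH^1(S_3, \End(V)) = 0$, and inflation-restriction gives the claim.
\end{proof}

Since $j$ is maximal, we can fix $\tau \in G_{K(V)}$ with $\phi(\tau) \ne 0$. Let $L$ be the field $K(E[2^{j+1}], E'[2^{j+1}])$. For any~$\chi$, we use $\alpha$ to identify $E'^\chi[2^j]$ with $M = E^\chi[2^j]$.

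\begin{lemma} \label{differ}
Let $\fq \notin S$ be a prime with Frobenius~$\tau|_L$, and let $\chi$ be ramified at~$\fq$. Then $\cL_\fq^j(E^\chi)$ and~$\cL_\fq^j(E'^\chi)$ are $\F_2$-vector spaces of dimension~$2$, and the local Tate pairing between them is nonzero.
\end{lemma}

\begin{proof}
By Lemma~\ref{local}, the two groups are isomorphic images of~$V$ under maps $\delta_j$ and~$\delta'_j$. By~\eqref{eq:phi}, $\delta'_j(P) - \delta_j(P)$ is represented by $\sigma \mapsto \phi(\sigma)P$. This class is inflated from
\[ \HH^1(G_\fq/I_\fq, M^{I_\fq}) = \Hom(G_\fq/I_\fq, V) , \]
so it is unramified, and it is nonzero when $\phi(\tau)P \ne 0$. For such a point~$P$, Lemma~\ref{local} shows that $\delta'_j(P) \notin \cL_\fq^j(E^\chi)$. The latter group is its own orthogonal complement.
\end{proof}

The finite group $H_0 = \HH^1(L|K, V)$ consists of classes unramified outside~$S$. Since $\HH^1(K(V)|K, V) = 0$, each of its nonzero elements is nonzero at some prime outside~$S$ that splits completely in~$K(V)$. Let $T_0$ be the union of~$S$ and one such prime for each element. We start with $T = T_0$, taking $\omega_v$ to be trivial for $v \in S$ and ramified for $v \in T_0 \setminus S$. By Lemma~\ref{local}, we have $\Sel(E,\omega) \cap H_0 = 0$, and this remains true when $\omega$ is extended to further primes.

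So at each stage, Lemma~\ref{kummer} gives an element of the coset~$\tau G_L$ on which all classes in~$\Sel(E,\omega)$ vanish. By Chebotarev's theorem and Lemma~\ref{raise}\,(1), we can then add a prime with Frobenius~$\tau|_L$ and increase $\dim\Sel(E,\omega)$ by~$2$. We do this $n$ times and obtain $T = T_0 \cup Q$ with $\#Q = n$ and $\dim\Sel(E,\omega) \ge 2n$.

Let $\chi_0$ and~$\fq_0$ be as in Lemma~\ref{global}, and set $S^* = T_0 \cup \{\fq_0\}$. We apply Corollary~\ref{deep} to~$E^{\chi_0}$ and $\Sigma = S^* \cup Q$, and multiply the resulting character by~$\chi_0$. This gives a character~$\chi$ with the following properties.
\begin{enumerate}
\item[(a)] It is ramified at all primes in~$Q$. Outside $S^* \cup Q$, it is ramified only at silent primes.
\item[(b)] The group $\Sel_2(E^\chi) = 2^{j-1}\Sel_{2^j}(E^\chi)$ has dimension at least $2n - O(1)$.
\item[(c)] We have $\rk E^\chi(K) \le 1$ and $\log_2\#\Sha(E^\chi)[2^k] \ge 2kn - O(1)$.
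\end{enumerate}
In~(b), we have used that $j \le k$.

\subsection{The case of isomorphic $2$-torsion: Applying reciprocity}

We set $d_i = \dim 2^{i-1}\Sel_{2^i}(E'^\chi)$, so that $\log_2\#\Sel_{2^k}(E'^\chi) = d_1 + \dots + d_k$.

\begin{proposition} \label{upper}
We have $d_i \le 2n + O(1)$ for all~$i$, and $d_j \le n + O(1)$.
\end{proposition}

\begin{proof}
By~(a), a class in $\Sel_2(E^\chi)$ or~$\Sel_2(E'^\chi)$ that vanishes at all primes in~$Q$ is unramified outside~$S^*$. The classes in $\HH^1(K,V)$ that are unramified outside~$S^*$ form a space of dimension~$O(1)$, because $T_0$ is fixed and $\dim\HH^1(K_{\fq_0},V) \le 4$. The local conditions at~$Q$ have dimension~$2$, so $d_i \le d_1 \le 2n + O(1)$.

Let $Y = \Sel_{2^j}(E^\chi)$ and $Y' = \Sel_{2^j}(E'^\chi)$, and consider the restriction maps
\[ \loc \colon Y \longrightarrow \cL = \bigoplus_{\fq \in Q} \cL_\fq^j(E^\chi), \qquad \loc \colon Y' \longrightarrow \cL' = \bigoplus_{\fq \in Q} \cL_\fq^j(E'^\chi) . \]
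By Lemma~\ref{local}\,(2), $\loc(y) = 0$ if and only if $2^{j-1}y \in \HH^1(K,V)$ vanishes at all primes in~$Q$. Together with (b) and the first paragraph, this gives
\[ \dim\loc(Y) \ge 2n - O(1) \qquad\text{and}\qquad d_j \le \dim\loc(Y') + O(1) . \]
Let $Y_0 \subseteq Y$ be the subgroup of classes that vanish at all places in~$S^*$. Its index is~$O(1)$, since $T_0$ is fixed and $\#\HH^1(K_{\fq_0},M) \le (\#M)^2$. So $\loc(Y_0)$ has codimension~$O(1)$ in~$\cL$.

Let $y \in Y_0$ and $y' \in Y'$. By global reciprocity, the local Tate pairings of $y$ and~$y'$ add up to zero. They vanish at the places in~$S^*$ by the choice of~$y$. They also vanish outside $S^* \cup Q$, where both classes are unramified or the local cohomology is zero. So $\loc(Y')$ is orthogonal to~$\loc(Y_0)$ under the sum of the local pairings at~$Q$.

By Lemma~\ref{differ}, $\cL$ and~$\cL'$ have dimension~$2n$, and this pairing between them has rank at least~$n$. Hence $\dim\loc(Y') \le n + O(1)$.
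\end{proof}

Proposition~\ref{upper} gives
\[ \log_2\#\Sel_{2^k}(E'^\chi) \le (2k-1)n + O(1) . \]
Comparing this with~(c), we obtain~\eqref{eq:goal}. This completes the proof of Theorem~\ref{main}.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Combine Proposition~\ref{easy} and Theorem~\ref{main}, using that $\Sha(E^\chi)[2^k]$ is a quotient of~$\Sel_{2^k}(E^\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Since $E[2]$ is irreducible, an isogeny $E \to E'$ of minimal degree has odd degree. So (1) implies~(2), and clearly (2) implies~(3). If (3) holds, then Theorem~\ref{main} shows that $E[2^m] \cong E'[2^m]$ for all~$m$. The sets of such isomorphisms are finite and nonempty, so their inverse limit is nonempty. The $2$-adic Tate modules of $E$ and~$E'$ are therefore isomorphic, and (1) follows from~\cite{Faltings}.
\end{proof}

\end{document}
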